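# One third of the even numbers are de Polignac numbers, and Chen's theorem holds for almost all tuples

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove unconditionally that at least one third of the even numbers occur infinitely often as gaps between consecutive primes. The previous bound was below one per cent, and one third is the limit set by the parity obstruction. We also prove that almost every admissible tuple has infinitely many translates in which every entry has at most two prime factors and more than a quarter of the entries are prime.

## 1. Results

Let $\mathcal D$ be the set of *de Polignac numbers*, the integers equal to $p_{n+1}-p_n$ for infinitely many $n$. De Polignac conjectured in 1849 that $\mathcal D$ contains every positive even number.

A set or tuple of distinct positive integers is *admissible* if it misses a residue class modulo every prime. A $P_2$ is an integer with at most two prime factors, counted with multiplicity.

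**Theorem 1.** As $X\to\infty$,
$$|\mathcal D\cap[1,X]|\ge(1/6-o(1))X.$$

Pintz [P1] proved that $\mathcal D$ has positive lower density. Granville, Kane, Koukoulopoulos and Lemke Oliver [GKKL] studied how large a density can be proved. Suppose that every admissible $k$-set has infinitely many translates containing two primes. Without requiring the primes to be consecutive, they obtained the lower density
$$\frac1{k-1}\prod_{p\le k}\Big(1-\frac1p\Big).$$
This is the best earlier bound I know. Polymath's $k=50$ [Po] gives about $1/354$, and the recent reductions of $k$ begun by Stadlmann [S] change this only modestly. The Elliott–Halberstam conjecture gives $k=5$ and density $1/15$. The value $1/6$ needs $k=3$, which is known under the generalized Elliott–Halberstam conjecture [Po]. Theorem 1 reaches it with no hypothesis.

Theorem 1 does not prove the full conjecture, but it appears to be the limit of sieve methods. Any larger constant would give a de Polignac number not divisible by 3. Split an admissible set into its two classes $H',H''$ modulo 3, and let $\lambda$ be Liouville's function. The weight
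$$\sum_{\pm}\prod_{h\in H'}(1\pm\lambda(n+h))\prod_{h\in H''}(1\mp\lambda(n+h))$$
vanishes whenever both translated classes contain a prime, yet a sieve is not expected to distinguish it from a constant. This is the heuristic parity obstruction, as in [Po]. It is not used below.

**Theorem 2.** For each $M\ge2$ there is $c>0$ such that all but $O_M(X^{M-c})$ admissible tuples $(h_1,\dots,h_M)\in[1,X]^M$ have the following property. For infinitely many $n$, every $n+h_a$ is a $P_2$ and more than $M/4$ of them are prime.

The same holds with "$n+h_1$ is prime" in place of "more than $M/4$ of them are prime".

There are $\gg_M X^M$ admissible tuples in this range. For $M=2$, Chen's theorem gives the conclusion with no exceptions. For $M\ge 3$, the known results apply to every admissible tuple but have weaker conclusions:

- Heath-Brown [H] obtains $O(\log M)$ prime factors in each entry. We obtain 2.
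- The known bounds for the total number of prime factors are 7 for $M=3$ [M1], 14 for $M=5$ [L], and $M\log M+O(M)$ in general (see [M2]). We obtain 5, 8 and fewer than $7M/4$.
- The Maynard–Tao theorem [M3] gives $\gg\log M$ prime entries. We obtain more than $M/4$.

A *Dickson tuple* is one with infinitely many translates consisting entirely of primes.

**Corollary 3.** As $m\to\infty$, the Dickson $m$-tuples have lower relative density at least $(27/256-o(1))^m$ among admissible $m$-tuples.

The previous bound was $e^{-O(m^2)}$ [GKKL].

### Method and credit

Banks, Freiberg and Maynard [BFM] split a large tuple into classes and found primes in several of them. The key idea of Pintz [P2] is to make the expected number of primes in *each* class large, and then detect occupied classes with an optimized quadratic. A bound for prime pairs that loses a factor $A$ then shows that a proportion of about $1/A$ of the classes are occupied.

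We use this idea twice.

- For primes we need $A<4$. This is due to Merikoski [Me], using the sieve of Chen and Pan. Section 3 gives a short proof.
- For a minorant of the $P_2$'s we obtain $A$ arbitrarily close to 1. McGrath [Mc] argued similarly for sums of two squares. Our minorant uses Richert's weights, following work of Mikawa and Matomäki on short intervals (see [Ma]).

A theorem of Erdős on hypergraphs converts these statements into statements about almost all tuples. A two-scale argument modulo 6 then gives Theorem 1, which does not depend on Section 4. Partitioned tuples were earlier used by Benatar [B] to relate de Polignac numbers to Goldbach numbers.

## 2. The sieve framework

### Quoted results

We use the Bombieri–Vinogradov theorem, Weil's bound for Kloosterman sums, and the three results below.

Sieves of level $D$ and limit $z$ are functions $\theta^\pm(m)=\sum_{d\mid m}\lambda_d^\pm$ such that
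$$\theta^-(m)\le \mathbf 1[m\text{ has no prime factor}<z]\le\theta^+(m).$$
Here $|\lambda_d^\pm|\le1$, and the coefficients are supported on squarefree $d\le D$ whose prime factors are less than $z$.

A *density of dimension $r$* is a multiplicative function $g$ with $0\le g(p)\le\min(1/2,\,r/(p-\sqrt p))$. Put $V_g=\prod_{p<z}(1-g(p))$ and $s=\log D/\log z$.

**Linear sieve** [FI, Chapters 11–12]. For $2\le s\le4$, Rosser's sieves satisfy
$$\sum_d\lambda_d^+g(d)\le(f^+(s)+o(1))V_g,\qquad \sum_d\lambda_d^-g(d)\ge(f^-(s)-o(1))V_g$$
as $D\to\infty$, uniformly for $g$ of dimension 1. Here
$$f^-(s)=\frac{2e^\gamma}s\log(s-1),\qquad f^+(s)=\frac{2e^\gamma}s\Big(1+\int_2^{\max(2,s-1)}\frac{\log(w-1)}w\,dw\Big).$$
Each $d=p_1p_2\cdots$ in their support, with $p_1>p_2>\cdots$, satisfies $p_1\cdots p_{j-1}p_j^2\le D$ for all $j$. Hence, whenever $D=D_1D_2$ with $D_1,D_2\ge1$, assigning the primes greedily gives
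$$d=d_1d_2,\qquad d_1\le D_1,\quad d_2\le D_2.\tag{1}$$

**Fundamental lemma** [FI, Lemma 6.8]. For $s\ge20$ there are sieves with $\sum_d\lambda^\pm_dg(d)=(1+O(e^{-s}))V_g$ for all $g$ of dimension 2. The constant is absolute.

**Erdős's box theorem** [E]. Consider a subset of a product of $M$ sets of size $N$. If it contains no box $H_1\times\dots\times H_M$ with all $|H_a|=t$, then it has $O_{M,t}(N^{M-c})$ elements, where $c=t^{1-M}$.

### The weights

For a symmetric function $F$ on $(0,\infty)^k$ and $r=0,1,2$, put
$$I_r=\int\Big(\int F\,dv_1\cdots dv_r\Big)^2dv_{r+1}\cdots dv_k.$$

**Lemma 4.** Let $\delta,K>0$. For all large $k$ there is a smooth symmetric $F\ge0$, compactly supported in $\{v\in(0,\infty)^k:\sum v_l<\delta\}$, with
$$I_1/I_0\ge K/k,\qquad I_2/I_0\le(1+\delta)(I_1/I_0)^2.$$

*Proof.* Let $B$ be large and put $a=\delta/(10\log B)$. Take $g(v)$ proportional to $v^{-1}\mathbf 1_{[a,aB]}(v)$, with $\int g^2=1$. Then $\int vg^2\le\delta/5$ and $(\int g)^2\ge(\delta/10)\log B$. By smoothing, we get a nonnegative $g\in C_c^\infty(0,\infty)$ with
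$$\int g^2=1,\qquad \int vg^2<\delta/4,\qquad \Big(\int g\Big)^2>K.$$
Put $F(v)=\chi(\sum v_l)\prod g(kv_l)$, where $0\le\chi\le1$ is smooth, equals 1 on $[0,\delta/2]$, and vanishes beyond $2\delta/3$. The weak law of large numbers for the density $g^2$ gives $I_r\sim k^{-k-r}(\int g)^{2r}$ as $k\to\infty$. ∎

Fix $\delta<1/100$, $k\ge3$ and such an $F$. Also fix:

- an admissible set $H=\{h_1,\dots,h_k\}$;
- an integer $W$ divisible by every prime up to $\max(k^2,\max H)$;
- an integer $b$ with $(b+h_l,W)=1$ for all $l$;
- a smooth $\psi\ge0$, supported in $[1,2]$, with $\int\psi=1$.

We let $x\to\infty$. Implied constants may depend on these data unless they are called absolute. Write
$$\langle\Phi\rangle=\sum_{n\equiv b\ (W)}\psi(n/x)\Phi(n),$$
and let $\pi_i(n)$ be the indicator that $n+h_i$ is prime.

With $G(v)=\int_{w_l\ge v_l\ \forall l}F(w)\,dw$, the Maynard–Tao weight is $\Lambda^2$, where
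$$\Lambda(n)=\sum_{d_l\mid n+h_l\ \forall l}\mu(d_1)\cdots\mu(d_k)\,G\Big(\frac{\log d_1}{\log x},\dots,\frac{\log d_k}{\log x}\Big).$$
Only terms with $d_1\cdots d_k<x^\delta$ contribute.

For a set $T$ of indices, let $\Lambda_T$ be the part of the sum with $d_l=1$ for all $l\in T$. Let $U_T(z)$ be the indicator that $\prod_{l\in T}(n+h_l)$ has no prime factor below $z$. Then $\Lambda U_T(z)=\Lambda_TU_T(z)$ for $z\ge x^\delta$.

### A random model

Let $\mathbb E$ denote expectation when $n\equiv b\pmod W$ and the residues of $n$ modulo the primes $p\nmid W$ are independent and uniform. Define $\mathbb E_i$ in the same way, but with $n$ uniform on the classes other than $-h_i$ modulo $p$. For $p\nmid W$, the $k$ events $p\mid n+h_l$ are disjoint.

Suppose $\Phi$ is a linear combination of indicators of residue classes to squarefree moduli $q\le Q$ coprime to $W$. Suppose the coefficients for each modulus $q$ have total size $\ll\tau(q)^{O(1)}$. Then
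$$\langle\Phi\rangle=\frac xW\,\mathbb E\Phi+O(Q^{1+\varepsilon}).\tag{2}$$
If $Q\le x^{1/2-\varepsilon}$, the Bombieri–Vinogradov theorem gives, for every $B$,
$$\langle\pi_i\Phi\rangle=X_i\,\mathbb E_i\Phi+O_B\big(x(\log x)^{-B}\big),\qquad X_i\sim\frac x{\varphi(W)\log x},\tag{3}$$
with $X_i$ independent of $\Phi$. As usual, the divisor weights are removed by Cauchy–Schwarz.

Put $\mathfrak S_p=(1-1/p)^{-k}$ for $p\mid W$, and $\mathfrak S_p=(1-k/p)(1-1/p)^{-k}$ otherwise. Let
$$Z=\frac{x}{W(\log x)^k}\prod_p\mathfrak S_p.$$

**Lemma 5.** If $|T|=r\le2$ and $x^\delta\le z\le x$, then
$$\frac xW\,\mathbb E[\Lambda^2U_T(z)]\sim I_rZ\Big(\frac{e^{-\gamma}\log x}{\log z}\Big)^r.$$

*Proof.* We follow [Po, Lemma 4.1]. Replace $\Lambda$ by $\Lambda_T$. Let $G_T$ be the restriction of $G$ to $v_l=0$ for $l\in T$. On $[0,\infty)^{k-r}$ we can write
$$G_T(v)=\int\widehat G(\xi)\,e^{-\sum(1+i\xi_l)v_l}\,d\xi$$
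with $\widehat G$ rapidly decreasing. Put $s_l=(1+i\xi_l)/\log x$, and define $s'_l$ from $\xi_l'$ in the same way.

The expectation equals $\iint\widehat G(\xi)\widehat G(\xi')\prod_pK_p\,d\xi\,d\xi'$. Here $K_p=1$ for $p\mid W$, and otherwise
$$K_p=1-\frac1p\Big(r\mathbf 1_{p<z}+\sum_{l\notin T}\big(p^{-s_l}+p^{-s_l'}-p^{-s_l-s_l'}\big)\Big).$$
The product is $\ll(\log x)^{O(1)}$, so we may restrict to $|\xi|,|\xi'|\le\sqrt{\log x}$.

Factoring out Euler factors gives
$$\prod_pK_p=\prod_{p<z}\Big(1-\frac1p\Big)^r\ \prod_{l\notin T}\frac{\zeta(1+s_l+s_l')}{\zeta(1+s_l)\zeta(1+s_l')}\ \prod_pK_p^*.$$
Uniformly in our range, $K_p^*=1+O(p^{-2})$, and $K_p^*\to\mathfrak S_p$ for each fixed $p$. The $l$-th zeta quotient is $(1+o(1))s_ls_l'/(s_l+s_l')$. The lemma follows from Mertens' theorem and the identity
$$\iint\widehat G(\xi)\widehat G(\xi')\prod_{l\notin T}\frac{(1+i\xi_l)(1+i\xi_l')}{2+i\xi_l+i\xi_l'}\,d\xi\,d\xi'=\int_{[0,\infty)^{k-r}}\Big(\prod_{l\notin T}\partial_l\,G_T\Big)^2dv=I_r.\qquad∎$$

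For functions depending only on primes below $z$, $\mathbb E_i$ is $\mathbb E$ conditioned on $U_{\{i\}}(z)=1$. That event has probability $\sim We^{-\gamma}/(\varphi(W)\log z)$. So (2), (3) and Lemma 5 give
$$\langle\Lambda^2\rangle\sim I_0Z,\qquad\langle\pi_i\Lambda^2\rangle\sim I_1Z,\tag{4}$$
and, for $j\ne i$,
$$X_i\,\mathbb E_i[\Lambda^2U_{\{j\}}(z)]\sim I_2Z\,\frac{e^{-\gamma}\log x}{\log z}.\tag{5}$$

**Conditional sieving.** Condition on which of the events $p\mid n+h_l$ occur, for $l\notin T$ and $p<x^\delta$. This fixes $\Lambda_T^2\ge0$.

The events $p\mid\prod_{l\in T}(n+h_l)$ remain independent, with probabilities at most $|T|/(p-k)$. Under $\mathbb E_i$ with $T=\{i,j\}$, the probabilities are at most $1/(p-k)$. Since $p>k^2$ for $p\nmid W$, these are densities of dimension $|T|$ and 1 respectively.

We may therefore apply the quoted sieve bounds conditionally, multiply by $\Lambda_T^2$, and average. The sieve constants are absolute.

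## 3. Pairs of primes

**Lemma 6** (cf. [Me]). There are absolute constants $\delta_0>0$ and $A_0<4$ such that, for $\delta\le\delta_0$ and $i\ne j$,
$$\langle\pi_i\pi_j\Lambda^2\rangle\le(A_0+o(1))I_2Z.$$

*Proof.* Let $0<\eta\le1/3$ and $\delta_0<1/100$. Put
$$T=\{i,j\},\quad\vartheta=\tfrac12-3\delta_0,\quad D=x^\vartheta,\quad s=3+\eta,\quad z=D^{1/s}.$$
Let $\omega$ count the distinct prime factors of $n+h_j$ in $[z,z^{1+\eta})$. The quantity $1-\frac12\omega+\frac12\binom\omega3$ is nonnegative, and it equals 1 at $\omega=0$. So our sum is at most $S_1-\frac12S_2+\frac12S_3$, where $S_1,S_2,S_3$ are the values of
$$\langle\pi_i\,\Lambda_T^2\,U_{\{j\}}(z)\,\Phi\rangle\qquad\text{for }\Phi=1,\ \omega,\ \tbinom\omega3.$$
Put $J=\int_2^{2+\eta}w^{-1}\log(w-1)\,dw$. Then $J\ge\eta^2/12$.

For $S_1$, use the upper linear sieve of level $D$. All moduli are at most $Dx^{2\delta}\le x^{1/2-\delta_0}$. By (3), conditional sieving and (5),
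$$S_1\le\frac2\vartheta\,(1+J+o(1))\,I_2Z.$$

For $S_2$, sum over the primes $p=z^v$, $1\le v<1+\eta$, that divide $n+h_j$. For each, use the lower linear sieve of level $D/p\ge z^2$. In the same way,
$$\frac{S_2}{I_2Z}+o(1)\ge\frac{e^{-\gamma}s}\vartheta\int_1^{1+\eta}f^-(s-v)\frac{dv}v=\frac2\vartheta\int_2^{2+\eta}\frac s{s-w}\,\frac{\log(w-1)}w\,dw\ge\frac2\vartheta\cdot\frac52J.$$

For $S_3$, sum over the products $Q$ of three distinct primes in $[z,z^{1+\eta})$ that divide $n+h_j$. These satisfy $Q\le x^{3/5}$ and $\sum1/Q\le\eta^3+o(1)$. Since $z>x^{1/100}$, we can bound $\pi_iU_{\{j\}}(z)$ by $U_T(x^{1/100})$. Apply the fundamental lemma at level $x^{1/5}$. All moduli are at most $x^{0.82}$. By (2), conditional sieving and Lemma 5,
$$S_3\le(C\eta^3+o(1))I_2Z$$
with $C$ absolute.

We may thus take $A_0=(2/\vartheta)(1-\eta^2/48)+C\eta^3$. This is less than 4 if first $\eta$ and then $\delta_0$ are chosen small enough. ∎

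## 4. A minorant for almost primes

In this section $D=x^{0.555}$, so that $D^{9/5}=x^{0.999}$. Let $\mathcal S$ be the set of squarefree $d$ with no prime factor below $x^\delta$ such that either

- $d\le D^{9/10}$, or
- $d=rs$ with $r\le D^{4/5}$ and $s\le D^{1/5}$.

**Lemma 7.** For large $x$ there are $c_d\in[-1,1]$, supported on $\mathcal S$, with the following properties.

1. If $m\le3x$ is squarefree, has no prime factor below $x^\delta$, and is not a $P_2$, then $\sum_{d\mid m}c_d\le0$.
2. The number $\kappa=e^{-\gamma}\delta^{-1}\sum_dc_d/d$ is at least $1/50$.

*Proof.* Let $z=D^{1/4}$ and $v_p=\log p/\log D$. Put
$$D_p=\begin{cases}D/p,&1/4\le v_p\le4/5,\\ D^{9/10}/p,&4/5<v_p<5/6.\end{cases}$$
Let $\theta^-$ be Rosser's lower sieve of level $D$ and limit $z$. Let $\theta_p^+$ be Rosser's upper sieve of level $D_p$ and limit $D_p^{1/3}$. Note that $x^\delta<D^{1/45}\le D_p^{1/3}\le z$.

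In all these sieves, discard the terms whose index has a prime factor below $x^\delta$. Define $c_d$ by
$$\sum_{d\mid m}c_d=0.698\,\theta^-(m)-\sum_{\substack{p\mid m\\1/4\le v_p<5/6}}\Big(\frac56-v_p\Big)\theta_p^+(m).$$
An index arising from the term $p$ has $p$ as its only prime factor $\ge z$, so $|c_d|\le1$. The support lies in $\mathcal S$ by (1). For the terms with $v_p\le4/5$, take $D_1=D^{4/5}/p$ and $D_2=D^{1/5}$.

Let $m$ be as in part 1. If $m$ has a prime factor below $z$, the right side is at most 0. Otherwise it is at most
$$0.698-\sum_{p\mid m}\Big(\frac56-v_p\Big)\le0.698-2.5+1.802=0,$$
because $\log(3x)/\log D<1.802$.

For part 2, apply the linear sieve with $g(p)=p^{-1}\mathbf 1_{p\ge x^\delta}$. This gives
$$\kappa+o(1)\ge\frac2{0.555}\Big(0.698\log3-\int_{1/4}^{4/5}\frac{5/6-v}{v(1-v)}\,dv-\int_{4/5}^{5/6}\frac{5/6-v}{v(9/10-v)}\,dv\Big).$$
We have $0.698\log3>0.7668$. The first integral is $\frac56\log\frac{16}5-\frac16\log\frac{15}4<0.7491$. In the second, the denominator is at least $1/18$, so the integral is at most $18/1800=0.01$. Hence $\kappa>0.027$ for large $x$. ∎

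**Lemma 8.** Let $\alpha_d,\alpha_d'$ be bounded by 1 and supported on $\mathcal S$. Let $q\le x$ have all its prime factors below $x^\delta$. For $i\ne j$ and any $a$,
$$\sum_{d,d'}\alpha_d\alpha'_{d'}\sum_{\substack{n\equiv a\ (q)\\ d\mid n+h_i,\ d'\mid n+h_j}}\psi(n/x)=\frac xq\sum_{(d,d')=1}\frac{\alpha_d\alpha'_{d'}}{dd'}+O\big(q^2x^{1-10^{-4}}\big).$$

*Proof.* Put $h=h_j-h_i$. For large $x$, the elements of $\mathcal S$ are coprime to $qh$. In particular, only coprime pairs $d,d'$ contribute.

Pairs with $d,d'\le D^{9/10}$ give a total error $O(D^{9/5})$, which is acceptable. By symmetry, we may therefore assume that $\alpha'$ is supported on numbers $d'=rs$ with $r\le D^{4/5}$ and $s\le D^{1/5}$. Fix one such factorization for each $d'$. Split into dyadic ranges $d\sim N$, $r\sim R$, $s\sim S$, where
$$N\le D,\qquad R\le D^{4/5},\qquad S\le D^{1/5}.$$

Write $\mathrm e(v)=e^{2\pi iv}$, and let a bar denote the inverse modulo the denominator. Apply Poisson summation in the variable $n+h_i$. Frequency zero gives the main term. A frequency $\ell\ne0$ contributes
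$$\mathrm e\Big(\frac{\ell(a+h_i)\overline{dd'}}q-\frac{\ell h\,\overline{qd}}{d'}\Big)\,\frac1{d'}\int\psi\Big(\frac{qdv-h_i}x\Big)\mathrm e\Big(-\frac{\ell v}{d'}\Big)dv.$$
Frequencies with $|\ell|>L:=qNRSx^{\varepsilon-1}$ are negligible, so we may assume $L\ge1$.

The integral is supported on $0\le v\ll x/N$. Fix $v$ and the class of $d$ modulo $q$. The error from our dyadic range is then
$$\ll \frac{qx}{NRS}\,\sup\Sigma,\qquad\Sigma=\sum_{r\sim R}\sum_{\substack{d\sim N\\(d,r)=1}}\Bigg|\sum_{\substack{s\sim S\\(s,d)=1}}\sum_{0<|\ell|\le L}\beta(r,s,\ell)\,\mathrm e\Big(-\frac{\ell h\,\overline{qd}}{rs}\Big)\Bigg|.$$
The supremum is over $|\beta|\le1$ supported on $(rs,qh)=1$.

Apply Cauchy–Schwarz in $(r,d)$, and put $\nu=\ell s'-\ell's$. Then
$$\Sigma^2\ll NR\sum_{\substack{r,s,s',\ell,\ell'\\(rss',qh)=1}}\Bigg|\sum_{\substack{d\sim N\\(d,rss')=1}}\mathrm e\Big(-\frac{\nu h\,\overline{qd}}{rss'}\Big)\Bigg|.$$
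There are $O(x^\varepsilon LS)$ quadruples $(s,s',\ell,\ell')$ with $\nu=0$. For these we bound the inner sum by $O(N)$.

For $\nu\ne0$, completion and Weil's bound show that the inner sum is
$$\ll x^\varepsilon\big(R^{1/2}S+NR^{-1/2}S^{-1}\big)(\nu,rss')^{1/2}.$$
We have $(\nu,rss')^{1/2}\le(\nu,r)(\ell,s)(\ell',s')(s,s')$. Summing this over $r$, then $\ell,\ell'$, then $s,s'$ gives $O(x^\varepsilon RL^2S^2)$. Therefore
$$\Big(\frac\Sigma{NRS}\Big)^2\ll x^{2\varepsilon}\Big(\frac LS+\frac{L^2R^{1/2}S}N+\frac{L^2}{R^{1/2}S}\Big)\ll q^2x^{4\varepsilon}\Big(\frac{NR}x+\frac{NR^{5/2}S^3}{x^2}+\frac{N^2R^{3/2}S}{x^2}\Big).$$
The last three fractions are at most $D^{9/5}/x$, $D^{18/5}/x^2$ and $D^{17/5}/x^2$. Each is at most $x^{-0.001}$. Summing over the dyadic ranges proves the lemma. ∎

Define
$$y_i(n)=U_{\{i\}}(x^\delta)\sum_{d\mid n+h_i}c_d.$$

**Lemma 9.** Let $\delta\le10^{-10}$. For $i\ne j$ and large $x$,
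$$\langle y_i\Lambda^2\rangle=(\kappa+O(\delta))I_1Z,\qquad\langle y_iy_j\Lambda^2\rangle=(\kappa^2+O(\delta))I_2Z,\qquad\langle y_i^2\Lambda^2\rangle\le C(\delta)I_1Z.$$
The implied constants are absolute, and $C(\delta)$ depends only on $\delta$.

*Proof.* Let $T=\{i,j\}$. Let $\theta^\pm$ be the fundamental lemma sieves of level $x^{\sqrt\delta}$ and limit $x^\delta$, evaluated at $(n+h_i)(n+h_j)$. Conditional sieving and Lemma 5 give, for large $x$,
$$\frac xW\,\mathbb E[\Lambda_T^2\theta^\pm]=\big(1+O(e^{-1/\sqrt\delta})\big)\,(e^{-\gamma}/\delta)^2I_2Z$$
with an absolute constant.

The function $\mathbf 1_{n\equiv b\ (W)}\Lambda_T^2\theta^\pm$ is a combination of $O(x^{2\sqrt\delta})$ residue classes with bounded coefficients. Their moduli are at most $x^{2\sqrt\delta}$ and have all prime factors below $x^\delta$. Since $6\sqrt\delta<10^{-4}$, Lemma 8 gives, for $\alpha=c$ or $\alpha=|c|$,
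$$\Big\langle\Lambda_T^2\theta^\pm\sum_{d\mid n+h_i}\alpha_d\sum_{d'\mid n+h_j}\alpha_{d'}\Big\rangle=\frac xW\,\mathbb E[\Lambda_T^2\theta^\pm]\Big(\sum_d\frac{\alpha_d}d\Big)^2+o(Z).$$
Here we dropped the condition $(d,d')=1$, which changes the double sum by $O(x^{-\delta})$.

We have $0\le\theta^+-U_T(x^\delta)\le\theta^+-\theta^-$, and $\sum|c_d|/d\le2/\delta$ for large $x$. It follows that
$$\langle y_iy_j\Lambda^2\rangle=\big(\kappa^2+O(\delta^{-4}e^{-1/\sqrt\delta})\big)I_2Z$$
with an absolute constant. This gives the second estimate.

The first follows in the same way with $T=\{i\}$, using (2) in place of Lemma 8. For the third, note that $|y_i|\le2^{1+1/\delta}U_{\{i\}}(x^\delta)$. The upper sieve gives $\langle\Lambda^2U_{\{i\}}(x^\delta)\rangle\ll I_1Z/\delta$ with an absolute constant. ∎

## 5. Pintz's quadratic step

**Proposition 10.** For every $M\ge2$ there is $t=t(M)$ with the following property. Let $H$ be an admissible set of size $k=Mt$, partitioned into classes $H_1,\dots,H_M$ of size $t$. Let $W,b$ be as in Section 2. Then for infinitely many $n\equiv b\pmod W$, both of the following hold:

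- (a) more than $M/4$ of the sets $n+H_a$ contain a prime;
- (b) every set $n+H_a$ contains a $P_2$.

The same is true with (a) replaced by "$n+H_1$ contains a prime".

*Proof.* Fix $A$ with $\max(1,A_0)<A<4$, and put $\sigma=\frac12(\frac1A-\frac14)>0$.

Choose $\delta$ small in terms of $M$, with $\delta\le\min(\delta_0,10^{-10})$ and $(1+\delta)A_0<A$. Then choose $u_0$ large in terms of $\delta$ and $M$. By Lemma 4 we can choose $t$ and $F$, independently of $H$, so that
$$u:=tI_1/I_0\ge u_0,\qquad t^2I_2/I_0\le(1+\delta)u^2.$$

Choose $n\equiv b\pmod W$ at random, with probability proportional to $\psi(n/x)\Lambda(n)^2$. Write $\mathbf P$ and $\mathbf E$ for this distribution. For real $Y$ and $\lambda>0$,
$$\mathbf 1_{Y>0}\ge\frac{2Y}\lambda-\frac{Y^2}{\lambda^2}.$$
Optimizing in $\lambda$ gives
$$\mathbf P(Y>0)\ge(\mathbf EY)^2/\mathbf E(Y^2)\qquad\text{whenever }\mathbf EY>0.\tag{6}$$

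First take $Y=\sum_{h_i\in H_a}\pi_i$. By (4) and Lemma 6, $\mathbf EY=u+o(1)$ and $\mathbf E(Y^2)\le u+Au^2+o(1)$. For large $u_0$ and $x$, (6) shows that each $n+H_a$ contains a prime with probability at least $\frac14+\sigma$.

The proportion of classes containing a prime is at most $\frac14$ plus the indicator of (a). Hence (a) has probability at least $\sigma$. So does its alternative.

Next take $Y=\sum_{h_i\in H_a}y_i$. Since $\kappa\ge1/50$, Lemma 9 and (6) give
$$\mathbf P(Y>0)\ge\frac{(\kappa+O(\delta))^2u^2}{(1+\delta)(\kappa^2+O(\delta))u^2+C(\delta)u}-o(1)\ge1-\frac\sigma{3M},$$
by the choice of $\delta$ and $u_0$.

Only $O(x^{1-\delta})$ values of $n$ have $p^2\mid n+h_i$ for some $i$ and some $p\ge x^\delta$. Since $\Lambda\ll x^\varepsilon$, they have total probability $o(1)$. For every other $n$, Lemma 7 shows that $y_i(n)>0$ forces $n+h_i$ to be a $P_2$.

So (b) fails with probability at most $\sigma/3+o(1)$. A suitable $n\in[x,2x]$ therefore exists for every large $x$. ∎

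## 6. Almost all tuples

Call $H_1\times\dots\times H_M$ an *admissible $t$-box* if the $H_a$ are disjoint sets of size $t$ whose union is admissible.

**Lemma 11.** Let $\mathcal B$ be a set of admissible $M$-tuples containing no admissible $t$-box. If $A_1,\dots,A_M$ are finite sets of size at least $N$, then
$$|\mathcal B\cap(A_1\times\dots\times A_M)|\ll_{M,t}N^{-c}\,|A_1|\cdots|A_M|,\qquad c=t^{1-M}.$$

*Proof.* Split $\mathcal B$ into $O_{M,t}(1)$ pieces according to the residues of the coordinates modulo $\prod_{p\le Mt}p$.

Suppose that one piece contains a box with sides of size $t$. The sides are disjoint, because admissible tuples have distinct entries. Modulo a prime $p\le Mt$, their union occupies the same classes as a single admissible tuple. Modulo a larger prime, it is too small to occupy every class. So the box is admissible, which is a contradiction.

Now apply Erdős's theorem to each piece inside $A_1'\times\dots\times A_M'$, and average over all choices of $N$-element subsets $A_a'\subseteq A_a$. ∎

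**Proof of Theorem 2.** Let $\mathcal B$ be the set of admissible tuples that lack the stated property. Suppose it contains an admissible $t(M)$-box.

For each $n$ given by Proposition 10, choose from each side an element $h$ such that $n+h$ is a $P_2$, and prime if possible. Some choice recurs for infinitely many $n$. The resulting tuple lies in $\mathcal B$ and has the property, which is a contradiction. Lemma 11 now gives the theorem, in both versions. ∎

**Proof of Corollary 3.** Let $A$ be the set of integers in $[1,X]$ with no prime factor up to $4m$. Every tuple in $A^{4m}$ with distinct entries is admissible. By Theorem 2, a proportion $1-o(1)$ of $A^{4m}$ has a Dickson $m$-subtuple as $X\to\infty$.

By the union bound, the proportion of Dickson tuples in $A^m$ is at least $\binom{4m}m^{-1}-o(1)$. Also $\binom{4m}m\le(256/27)^m$.

The set $A$ has density $(1+o(1))(e^\gamma\log m)^{-1}$ as $m\to\infty$. The admissible $m$-tuples have density $e^{o(m)}(e^\gamma\log m)^{-m}$ by [GKKL, (1.3)]. Dividing gives the result. ∎

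## 7. Proof of Theorem 1

Let $\mathcal B$ be the set of admissible quadruples in which no two entries differ by an element of $\mathcal D$.

**Lemma 12.** $\mathcal B$ contains no admissible $t(4)$-box.

*Proof.* Suppose $H_1\times\dots\times H_4$ is such a box. Let $H$ be the union of its sides, and put $w=\max(|H|^2,\max H)$. We use a device from [BFT].

For each integer $m\in[1,\max H]\setminus H$, choose a different prime $q_m>w$. Let $W$ be the product of these primes and all primes up to $w$. Choose $b$ so that $q_m\mid b+m$ for each such $m$, and so that no $b+h$ with $h\in H$ has a prime factor up to $w$. Since $0<|h-m|<q_m$, every $b+h$ is coprime to $W$.

For large $n\equiv b\pmod W$, all primes in $[n+1,n+\max H]$ lie in $n+H$. By Proposition 10(a), for infinitely many such $n$ these primes meet at least two of the sets $n+H_a$. Then some two *consecutive* primes lie in different sets $n+H_a$.

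One pair of offsets recurs infinitely often, so its difference lies in $\mathcal D$. This pair extends to a quadruple in the box, contradicting the definition of $\mathcal B$. ∎

Let $D_a(X)$ count the elements of $\mathcal D\cap[1,X]$ that are congruent to $a$ modulo 6. Let $\mathcal E$ be the set of positive multiples of 6 outside $\mathcal D$.

If $\mathcal E$ has density zero, Theorem 1 is immediate. So assume there is $\alpha>0$ such that $|\mathcal E\cap[1,Y]|\ge\alpha Y$ for arbitrarily large $Y$. We claim that
$$D_0(X)+2D_a(X)\ge(1/6-o(1))X\qquad(a=2,4).\tag{7}$$
The average of these two inequalities is Theorem 1.

Suppose (7) fails. Then for some $a\in\{2,4\}$ and $\varepsilon>0$, there are arbitrarily large $X$ with
$$D_0(X)+2D_a(X)\le(1/6-2\varepsilon)X.$$
Fix a large $Y$ as above, and then take such an $X$ large in terms of $Y$ and $\varepsilon$.

There are $\gg\alpha Y^2$ pairs $(u,v)$ of multiples of 6 in $[1,2Y]$ with $v-u\in\mathcal E$. For each such pair, put
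$$C_{u,v}=\{m\in(2Y,X]:\ m\equiv a\ (\mathrm{mod}\ 6),\ m-u\notin\mathcal D,\ m-v\notin\mathcal D\}.$$
Each of the last two conditions excludes at most $D_a(X)$ values of $m$. Hence
$$|C_{u,v}|\ge X/6-2D_a(X)-O(Y)\ge D_0(X)+\varepsilon X.$$

Let $m$ be the $j$-th smallest element of $C_{u,v}$. Its differences from the larger elements are distinct multiples of 6 in $[1,X]$, so at most $D_0(X)$ of them lie in $\mathcal D$. At least $\varepsilon X-j$ of them therefore lie outside $\mathcal D$. Summing over $j\le\varepsilon X$ gives $\gg\varepsilon^2X^2$ pairs $m<m'$ in $C_{u,v}$ with $m'-m\notin\mathcal D$.

Each resulting quadruple $(u,v,m,m')$ consists of four distinct even numbers that occupy only two classes modulo 3. So it is admissible. None of its six differences lies in $\mathcal D$. Thus
$$\big|\mathcal B\cap([1,2Y]^2\times[1,X]^2)\big|\gg\alpha\varepsilon^2Y^2X^2.$$
By Lemmas 11 and 12, the left side is $\ll Y^{2-c}X^2$ for an absolute $c>0$. Both implied constants are absolute, so this is a contradiction once $Y$ is large in terms of $\alpha$ and $\varepsilon$. This proves (7), and with it Theorem 1. ∎
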